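\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb,esint,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\bv{\mathbf{v}}
\def\cO{\mathcal{O}}
\def\cT{\mathcal{T}}
\def\cD{\mathcal{D}}
\def\cK{\mathcal{K}}
\def\Div{\operatorname{div}}
\def\eps{\varepsilon}

\begin{document}

\title[Steady Euler flows with prescribed topology]{Steady Euler flows with prescribed streamline topology in a periodic channel}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the energy minimization problem of Arnold and Moffatt for fields without zeros in a periodic channel bounded by two arbitrary smooth graphs. Every such divergence-free field, tangent to the walls, is carried by an area-preserving diffeomorphism to exactly one steady Euler flow. This flow is smooth and is the limit of every minimizing sequence, so no current sheet forms. No smallness is assumed. If the field vanishes on finitely many streamlines, we construct a minimizer whose singularities lie on those streamlines, and we show that current sheets do occur there. The proof has three steps. First, since the streamlines have no net turning, the total curvature and the Bernoulli function are bounded. Second, a new identity involving the periods of the streamlines bounds the logarithm of the horizontal speed in $H^1$. Third, these two bounds together keep the flow away from stagnation, and a continuity argument applies.
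\end{abstract}

\maketitle

\section{Introduction}

We consider the stationary Euler system in a planar domain $\Omega$,
\begin{equation}\label{Euler}
\bv\cdot\nabla\bv+\nabla P=0,\quad \Div\bv=0\quad\hbox{in }\Omega,
\qquad \bv\cdot\mathbf n=0\quad\hbox{on }\partial\Omega .
\end{equation}
The same system governs magnetostatic equilibria. In that setting $\bv$ is the magnetic field, $-P$ is the total pressure, and the vorticity $\omega=\partial_1v_2-\partial_2v_1$ is the current density.

A field frozen into an incompressible fluid can be changed only by volume-preserving diffeomorphisms, and steady flows are the critical points of the energy under such changes. Arnold \cite{Ar} posed the problem of minimizing the energy on such an orbit; see also \cite[Chapter III]{AK}. Moffatt \cite{Mo} proposed to construct steady flows of any prescribed topology in this way. The obstacle, identified by Parker \cite{Pa}, is that the relaxed field may have tangential discontinuities, called current sheets. The question is therefore which fields can be carried to a \emph{smooth} steady flow.

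In three dimensions there are locally generic obstructions \cite{EP}. In two dimensions the problem amounts to the nonlocal equation of Grad, Hu and Stevens \cite{GHS}, which was studied variationally by Laurence and Stredulinsky \cite{LS}. The relaxation dynamics was investigated in \cite{Br,BFV}. The result closest to ours is due to Constantin, Drivas and Ginsberg \cite{CDG}: an Arnold-stable steady flow with bounded periods can be carried to a steady flow in every sufficiently close domain. In a straight channel, flows without stagnation points, and more generally without islands, are shear flows \cite{HN,DN,GXX2}. To our knowledge, even for fields without zeros, existence of a smooth steady flow on a given orbit was known only in symmetric domains and in perturbative situations.

Here we answer the question for all such fields in the channels
\[
\Omega=\{x\in\T\times\R:\ b_0(x_1)<x_2<b_1(x_1)\},\qquad \T=\R/\mathbb Z,
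\]
where $b_0<b_1$ are arbitrary functions in $C^\infty(\T)$.

We write $\bv=\nabla^\perp u=(-\partial_2u,\partial_1u)$ and $q=|\bv|$, and we call $u$ \emph{steady} if $\bv$ solves \eqref{Euler} for some $P$. The energy and the orbit are
\[
E(u)=\int_\Omega|\nabla u|^2\,dx,\qquad \cO(u_0)=\{u_0\circ\Phi\},
\]
where $\Phi$ runs over the smooth diffeomorphisms of $\overline\Omega$ that preserve the area form and each wall. A function $u\in C^\infty(\overline\Omega)$ is called \emph{regular}, with flux $m>0$, if it has no critical point, vanishes on the lower wall, and equals $m$ on the upper wall. Up to sign, every smooth divergence-free field that is tangent to the walls and has no zero comes from a regular function. The streamlines $\Gamma_r=\{u=r\}$, $0\le r\le m$, are then closed curves isotopic to the walls, with periods
\[
T(r)=\int_{\Gamma_r}\frac{ds}{q}.
\]
If $2\pi\varphi$ is the angle variable on the streamlines, the area form is $T(r)\,dr\,d\varphi$. Hence two regular functions lie on the same orbit exactly when they have the same flux and the same period function.

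Our main result is the following.

\begin{theorem}\label{thm_main}
For every regular $u_0$, the orbit $\cO(u_0)$ contains exactly one steady function $u$. Moreover, there is a constant $C$ such that
\begin{equation}\label{stability}
\|\nabla\tilde u-\nabla u\|_{L^2(\Omega)}^2\le C\big(E(\tilde u)-E(u)\big)\qquad\hbox{for all }\tilde u\in\cO(u_0).
\end{equation}
In particular, every minimizing sequence converges in $H^1$ to the smooth function $u$.
\end{theorem}

The absence of zeros is the exact condition, in the following sense.

\begin{coro}\label{coro}
For $V\in C^\infty([0,1])$, $V\not\equiv0$, the following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $V$ has no zero.
\item For every channel $\Omega$ of area one, some diffeomorphism from $\T\times[0,1]$ onto $\overline\Omega$, preserving the area form and the order of the walls, carries $(V(x_2),0)$ to a steady flow.
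\end{enumerate}
\end{coro}

When the field does vanish on some streamlines, these are the only places where singularities can form.

\begin{theorem}\label{thm_sheet}
Let $z_0$ be regular with flux one, let $\Psi\in C^\infty([0,1])$, and assume that $Z=\{\Psi'=0\}$ is a finite subset of $(0,1)$. Then some sequence $z_j\in\cO(z_0)$ converges uniformly to a function $z$ whose level sets are Lipschitz graphs, and $u=\Psi\circ z$ has the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\Psi\circ z_j\to u$ in $H^1(\Omega)$, and $E(u)$ is the infimum of $E$ on $\cO(\Psi\circ z_0)$.
\item $\bv=\nabla^\perp u$ is a bounded weak solution of \eqref{Euler}. It is smooth and nonzero in $\overline\Omega\setminus z^{-1}(Z)$.
\item Suppose that $b_0\equiv0$, that $c=\min Z$ satisfies $\Psi''(c)\ne0$, and that $|\{z_0<c\}|>\min b_1$. Then $\{z=c\}$ is a current sheet: the circulation of $\bv$ along $\{z=t\}$ stays away from zero as $t\to c$, and changes sign at $t=c$.
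\end{enumerate}
\end{theorem}

We add three comments.

\begin{remark}
Theorem \ref{thm_main} classifies the steady flows in $\Omega$ that have no stagnation point. Up to sign, they correspond bijectively to the positive functions $T\in C^\infty([0,m])$, $m>0$, with $\int_0^mT\,dr=|\Omega|$. For straight walls this is the periodic form of the theorem of Hamel and Nadirashvili \cite{HN}.
\end{remark}

\begin{remark}
A current sheet on the neutral line of a rippled channel was predicted by Hahm and Kulsrud \cite{HK} and computed numerically in \cite{ZHQB}. Part (iii) of Theorem \ref{thm_sheet} proves the phenomenon for large ripples. It does not cover the small symmetric ripples of \cite{HK}.
\end{remark}

\begin{remark}
The assumption that the walls are graphs is used throughout. We make no claim about general annuli or simply connected domains, or about convergence of the time-dependent relaxation equations.
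\end{remark}

The difficulty is that the vorticity is not prescribed. It is a Lagrange multiplier, and it could concentrate on a streamline. We control it by the method of Gui, Wang, Xu and Yang \cite{GWXY}. With $\theta$ the angle of the velocity, they estimate the total curvature
\[
\cT=\int_\Omega q^2|\nabla\theta|^2\,dx,
\]
introduced for Euler flows in \cite{GXX1}, through the formula
\begin{equation}\label{key1}
q^2|\nabla\theta|^2=-\tfrac12\Delta P+\omega\,\bv\cdot\nabla\theta ,
\end{equation}
whose integrated form appears in \cite{GXX2}. The first term on the right is a divergence. In the second, $\omega$ is constant on streamlines, so the coarea formula leaves only their net turning. They use this to prove rigidity in a straight strip. We use it as an a priori estimate between curved walls.

The bound on $\cT$ degenerates where $q$ is small, so a second estimate is needed. If $\Delta u=f(u)$ and $\ell=\log\partial_2u$, then
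\begin{equation}\label{key2}
|\nabla\ell|^2=-\Delta\ell+f'(u).
\end{equation}
This substitution is classical for positive Jacobi fields \cite{FS}. The new observation is that \eqref{key2} has the same structure as \eqref{key1}, with the period of a streamline in the role of its turning. The period is exactly what the orbit prescribes. After integration along streamlines, $f'$ cancels and $f$ appears only against $T'$. This bounds $\ell$ in $H^1$. A reverse H\"older inequality then improves the bound on $\cT$ and excludes stagnation.

Section \ref{sec_id} derives the identities along streamlines. The total curvature is estimated in Section \ref{sec_TC} and the speed in Section \ref{sec_speed}. Theorem \ref{thm_main} is proved in Section \ref{sec_exist}, and the results on fields with zeros in Section \ref{sec_zero}.

\section{Streamline identities}\label{sec_id}

In this section $u$ is regular and steady. The vorticity is constant on each $\Gamma_r$, so for some smooth $f$ and $B$,
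\[
\Delta u=f(u),\qquad P=B(u)-\tfrac12q^2,\qquad B'=f .
\]
Put $L=\max(\|b_0'\|_\infty,\|b_1'\|_\infty)$. The first lemma follows from the sliding method \cite{BN}, as in \cite{HN}.

\begin{lemma}\label{lem_graph}
We have $\partial_2u>0$ in $\overline\Omega$, and each $\Gamma_r$ is a graph $x_2=h(x_1,r)$ with $|\partial_1h|\le L$.
\end{lemma}

\begin{proof}
For $t>0$ let $w_t(x)=u(x_1,x_2+t)-u(x)$ on $\{b_0\le x_2\le b_1-t\}$. Since $0<u<m$ in $\Omega$, we have $w_t>0$ where $x_2=b_0$ or $x_2=b_1-t$. Suppose that $w_t\le0$ somewhere for some $t>0$, and take the largest such $t$. Then $w_t\ge0$, and $w_t$ has an interior zero. As $\Delta w_t=k(x)w_t$ with $k$ bounded, $w_t$ vanishes on a component of $\{b_0<x_2<b_1-t\}$. This contradicts its positivity on the boundary. Hence $\partial_2u\ge0$.

Both $\partial_1u$ and $\partial_2u$ solve $\Delta w=f'(u)w$. On the walls $\partial_1u=-b_i'\partial_2u$, so $\partial_2u>0$ there, and therefore everywhere. The slope $\sigma=-\partial_1u/\partial_2u$ solves $\Div((\partial_2u)^2\nabla\sigma)=0$ and equals $b_i'$ on the walls. Thus $|\sigma|\le L$.
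\end{proof}

Let $\theta=\arctan\sigma$, $\tau=(\cos\theta,\sin\theta)$ and $n=(-\sin\theta,\cos\theta)$. Then $\nabla u=qn$ and $\bv=-q\tau$. Write $\partial_s=\tau\cdot\nabla$ and $\partial_n=n\cdot\nabla$. The curl and the divergence of $qn$ give $\partial_sq=-q\partial_n\theta$ and $\partial_nq=q\partial_s\theta+f(u)$. Equivalently,
\begin{equation}\label{CR}
\nabla\log q=\nabla^\perp\theta+\frac{f(u)}q\,n,\qquad \nabla P=-q^2\nabla^\perp\theta .
\end{equation}
The divergence of the second relation is \eqref{key1}. That relation also gives the known equations (see \cite{GXX1,GLXX})
\begin{equation}\label{elliptic}
\Div(q^2\nabla\theta)=0,\qquad \Div(q^{-2}\nabla P)=0 .
\end{equation}
By the divergence theorem and the coarea formula, every $C^1$ vector field $X$ satisfies
\begin{equation}\label{flux}
\frac d{dr}\int_{\Gamma_r}X\cdot n\,ds=\int_{\Gamma_r}\Div X\,\frac{ds}q .
\end{equation}
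Let $\gamma(r)=\int_{\Gamma_r}q\,ds$. Note that $T(r)=\int_{\Gamma_r}dx_1/\partial_2u$.

\begin{lemma}\label{lem_means}
After adding a constant to $P$ and $B$, we have
\begin{gather}
\int_{\Gamma_r}P\,dx_1=0,\qquad B(r)=\frac12\int_{\Gamma_r}q^2\,dx_1,\label{B}\\
\Big(B-\frac\gamma T\Big)'=-\gamma\Big(\frac1T\Big)',\label{Bode}\\
f(r)\int_{\Gamma_r}q^{-3}\,ds=-T'(r)-2\int_{\Gamma_r}q^{-2}\partial_s\theta\,ds .\label{f}
\end{gather}
\end{lemma}

\begin{proof}
We use \eqref{flux} three times. The field $X=v_2\bv+(0,P)$ is divergence-free and $X\cdot n\,ds=P\,dx_1$, which gives \eqref{B}. The field $X=\nabla u$ gives $\gamma'=fT=B'T$, the averaged equation of \cite{GHS}, and hence \eqref{Bode}. The field $X=n/q$ has divergence $-f/q^2-2\partial_s\theta/q$, which gives \eqref{f}.
\end{proof}

We keep this normalization of $P$. Next we integrate \eqref{key1} and \eqref{key2} along streamlines. Set
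\[
\ell=\log\partial_2u,\qquad K(r)=\frac12\int_{\Gamma_r}q^2\partial_s\theta\,ds,\qquad
\Lambda(r)=\int_{\Gamma_r}\tan\theta\,\partial_s\ell\,ds .
\]

\begin{lemma}\label{lem_key}
For every $r\in[0,m]$,
\begin{align}
\int_{\Gamma_r}q^2|\nabla\theta|^2\,\frac{ds}q&=K'(r),\label{K}\\
\int_{\Gamma_r}|\nabla\ell|^2\,\frac{ds}q&=-B'(r)T'(r)-\Lambda'(r).\label{Lambda}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{CR}, $\int_{\Gamma_r}\partial_nP\,ds=-2K(r)$. So \eqref{key1} and \eqref{flux} show that the left side of \eqref{K} equals $K'(r)-f(r)\int_{\Gamma_r}\partial_s\theta\,ds$. The last integral is the net turning of $\Gamma_r$, which is zero.

Formula \eqref{key2} follows from $\Delta\partial_2u=f'(u)\partial_2u$. Since $\ell=\log q+\log\cos\theta$, \eqref{CR} gives
\[
\partial_n\ell=\frac{f(u)}q+\tan\theta\,\partial_s\ell+\partial_s\tan\theta .
\]
Thus $\int_{\Gamma_r}\partial_n\ell\,ds=fT+\Lambda$. By \eqref{key2} and \eqref{flux}, the left side of \eqref{Lambda} equals $f'T-(fT+\Lambda)'=-fT'-\Lambda'$.
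\end{proof}

\section{Boundedness of the total curvature}\label{sec_TC}

In this section and the next, $u$ is regular and steady, and
\begin{equation}\label{hyp}
E(u)\le M,\qqu\sup_{[0,m]}\frac1T+\int_0^m\Big|\Big(\frac1T\Big)'\Big|\,dr\le M .
\end{equation}
Constants may depend on $M$, on finitely many derivatives of $b_0$ and $b_1$, and on a lower bound for $b_1-b_0$. By Lemma \ref{lem_graph}, $ds$ is comparable to $dx_1$ on streamlines, and $q$ is comparable to $\partial_2u$.

\begin{prop}\label{prop_TC}
We have $\cT+\max B\le C$.
\end{prop}

\begin{proof}
Let $B_*=\max B$. On the walls $|\partial_s\theta|\le C$, so \eqref{K} and \eqref{B} give
\[
\cT=K(m)-K(0)\le CB_* .
\]
By \eqref{CR}, $\|\nabla P\|_{L^1}\le E(u)^{1/2}\cT^{1/2}\le C\sqrt{B_*}$. The pressure has mean zero on the lower wall, so Poincar\'e's inequality gives $\|P\|_{L^1}\le C\sqrt{B_*}$. Therefore
\[
|\Omega|\min B\le\int_\Omega\big(P+\tfrac12q^2\big)\,dx\le C+C\sqrt{B_*}.
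\]
Also $\gamma\le C\sqrt{B}$ by \eqref{B}. Then \eqref{Bode} and \eqref{hyp} give $B_*-\min B\le C\sqrt{B_*}$. Altogether $B_*\le C+C\sqrt{B_*}$, and the claim follows.
\end{proof}

We also need to know that distinct streamlines stay apart.

\begin{lemma}\label{lem_modulus}
For each $\delta>0$ there is $\rho>0$, depending only on $\delta$, $M$ and an upper bound for $L$, such that $|x-y|\le\rho$ implies $|u(x)-u(y)|<\delta$.
\end{lemma}

\begin{proof}
Suppose $|u(x)-u(y)|\ge\delta$, and let $d=|x-y|$. Above the abscissa $x_1+t$, the streamlines through $x$ and $y$ are at most $(1+L)d+2L|t|$ apart. The Cauchy--Schwarz inequality on vertical segments gives
\[
M\ge\int_{-1/2}^{1/2}\frac{\delta^2\,dt}{(1+L)d+2L|t|}.
\]
The right side tends to infinity as $d\to0$.
\end{proof}

\section{Absence of stagnation}\label{sec_speed}

We now bound the speed from above and below. With Theorem \ref{thm_sheet} in mind, we make the estimates local in $r$. Fix a closed interval $J\subset[0,m]$ and $\delta>0$, and set
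\[
J_a=\{r\in[0,m]:\operatorname{dist}(r,J)\le a\delta\},\qquad
\Omega_a=\{x\in\overline\Omega:u(x)\in J_a\}.
\]
Constants may now also depend on $\delta$ and on finitely many of the norms $\|T\|_{C^k(J_4)}$.

\begin{prop}\label{prop_speed}
On $\Omega_0$ we have $\partial_2u\ge1/C$ and $|\nabla^ku|\le C_k$ for all $k\ge1$.
\end{prop}

Choose $\eta\in C^\infty([0,m];[0,1])$ with $\eta=1$ on $J_3$, $\eta=0$ outside $J_4$, and $|\eta'|\le2/\delta$. Put $\chi=\eta(u)\ell$.

\begin{lemma}\label{lem_log}
We have $\|\chi\|_{H^1(\Omega)}\le C$.
\end{lemma}

\begin{proof}
Since $|\ell|\le\partial_2u+1/\partial_2u$, Proposition \ref{prop_TC} gives
\begin{equation}\label{L1}
\int_{\Gamma_r}|\ell|\,dx_1\le\sqrt{2B(r)}+T(r)\le C\qquad(r\in J_4).
\end{equation}
Multiply \eqref{Lambda} by $\eta^2$ and integrate by parts:
\[
\int_\Omega\eta(u)^2|\nabla\ell|^2\,dx
=\int_0^mB\,(\eta^2T')'\,dr-\big[\eta^2(BT'+\Lambda)\big]_0^m+2\int_0^m\eta\eta'\Lambda\,dr .
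\]
The terms containing $B$ are bounded by Proposition \ref{prop_TC}. On a wall, $\Lambda=-\int b_i''\,\ell\,dx_1$, which is bounded by \eqref{L1} whenever $\eta\ne0$ there. By the coarea formula, the last term is at most
\[
2L\int_\Omega\eta(u)|\eta'(u)|\,|\nabla\ell|\,q\,dx\le\frac12\int_\Omega\eta(u)^2|\nabla\ell|^2\,dx+CE(u).
\]
Hence $\|\eta(u)\nabla\ell\|_{L^2}\le C$. Moreover $\ell^2q\le C(1+q^2)$, so
\[
\int_\Omega\eta'(u)^2\ell^2q^2\,dx\le C\int_{J_4}\int_{\Gamma_r}(1+q^2)\,ds\,dr\le C .
\]
Thus $\|\nabla\chi\|_{L^2}\le C$. By \eqref{L1}, $\chi$ is bounded in $L^1$ on the walls, and Poincar\'e's inequality finishes the proof.
\end{proof}

Extend $\chi$ to $\T\times\R$ with bounded $H^1$ norm, and let $a=e^\chi$. On $\Omega_3$ the weight $a$ is comparable to $q$. Write $\chi_D$ for the mean of $\chi$ over a disc $D$. Trudinger's inequality \cite[Theorem 7.15]{GT}, extension and scaling give
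\begin{equation}\label{Trud}
\fint_De^{k|\chi-\chi_D|}\le C_k,\qquad \int_De^{k|\chi|}\le C_k
\end{equation}
for every $k$ and every disc of radius at most $1/4$. In particular, all positive and negative powers of $q$ are bounded in $L^1(\Omega_3)$.

We use Gehring's lemma in the following form \cite[Chapter V, Proposition 1.1]{Gi}. Let $g\in L^2(D_0)$ and $a\in L^4(D_0)$ be nonnegative on a disc $D_0$, and suppose that
\begin{equation}\label{RH}
\fint_Dg^2\le C\Big(\fint_{4D}g^{3/2}\Big)^{4/3}+C\fint_{4D}a^2\qquad\hbox{whenever }4D\subset D_0 .
\end{equation}
Then, for some $p\in(2,4)$ depending only on $C$, the norm $\|g\|_{L^p(\frac12D_0)}$ is bounded in terms of $C$, the radius of $D_0$, $\|g\|_{L^2(D_0)}$ and $\|a\|_{L^4(D_0)}$.

\begin{lemma}\label{lem_Lp}
There is $p>2$ such that $\|q\nabla\theta\|_{L^p(\Omega_2)}\le C$.
\end{lemma}

\begin{proof}
Let $\vartheta$ be a smooth extension of the boundary values $\arctan b_i'$, with $|\nabla\vartheta|\le C$. Extend $\phi=\theta-\vartheta$ by zero outside $\Omega$, and set $g=a|\nabla\phi|$. By Lemma \ref{lem_modulus}, every point of $\Omega_2$ is the center of a disc $D_0$ of a fixed small radius with $D_0\cap\Omega\subset\Omega_3$. Proposition \ref{prop_TC} and \eqref{Trud} bound $\|g\|_{L^2(D_0)}$ and $\|a\|_{L^4(D_0)}$. It remains to prove \eqref{RH}.

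Let $D$ have radius $\rho$, with $4D\subset D_0$. If $2D\subset\Omega$, let $\kappa$ be the mean of $\phi$ over $4D$. Otherwise let $\kappa=0$; in this case $\phi$ vanishes on a fixed proportion of $4D$. Test the first equation in \eqref{elliptic} with $\zeta^2(\phi-\kappa)$, where $\zeta$ is a standard cutoff equal to one on $D$ and supported in $2D$. This gives
\[
\fint_Dg^2\le\frac C{\rho^2}\fint_{4D}a^2|\phi-\kappa|^2+C\fint_{4D}a^2 .
\]
Put $a_0=\exp\chi_{4D}$. By H\"older's inequality, \eqref{Trud} and the Sobolev--Poincar\'e inequality,
\begin{align*}
\frac1{\rho^2}\fint_{4D}a^2|\phi-\kappa|^2
&\le\frac{Ca_0^2}{\rho^2}\Big(\fint_{4D}|\phi-\kappa|^4\Big)^{1/2}
\le C\Big(\fint_{4D}\big(a_0|\nabla\phi|\big)^{4/3}\Big)^{3/2}\\
&\le C\Big(\fint_{4D}g^{3/2}\Big)^{4/3}\Big(\fint_{4D}(a_0/a)^{12}\Big)^{1/6}.
\end{align*}
The last factor is bounded by \eqref{Trud}, so \eqref{RH} holds. Finally, $\Omega_2$ is covered by a bounded number of the discs $\frac12D_0$.
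\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_speed}]
Fix $2<p_2<p_1<p$. By Lemma \ref{lem_Lp} and \eqref{Trud}, both $\nabla\theta$ and $\nabla\theta/q$ are bounded in $L^{p_1}(\Omega_2)$. H\"older's inequality gives $\int_{\Gamma_r}q^{-3}ds\ge T^3/|\Gamma_r|^2\ge1/C$. So \eqref{f} yields
\[
|f(r)|\le C+C\int_{\Gamma_r}\frac{|\nabla\theta|}q\,\frac{ds}q\qquad(r\in J_2).
\]
The measure $ds/q$ has bounded mass $T(r)$. By Jensen's inequality and the coarea formula,
\[
\int_{\Omega_2}|f(u)|^{p_1}dx\le C+C\int_{\Omega_2}\Big(\frac{|\nabla\theta|}q\Big)^{p_1}dx\le C .
\]
Now \eqref{CR} and \eqref{Trud} bound $\log q$ and $\theta$ in $W^{1,p_2}(\Omega_2)$. By Lemma \ref{lem_modulus} and Morrey's inequality, both are bounded in $C^\alpha(\Omega_1)$, where $\alpha=1-2/p_2$. Thus $\partial_2u\ge1/C$ on $\Omega_1$, and $u$ is bounded in $C^{1,\alpha}(\Omega_1)$.

Suppose that $u$ is bounded in $C^{k,\alpha}$, $k\ge1$, on a band $\Omega_a$ with $0<a\le1$. Then so is the graph function $h$, and $q^2$ is bounded in $C^{k-1,\alpha}$. The Schauder estimates \cite[Chapter 6 and Section 8.11]{GT}, applied to \eqref{elliptic}, bound $\theta$ in $C^{k,\alpha}(\Omega_{a/2})$. Writing the integrals in \eqref{f} in the variable $x_1$, we get a bound for $f$ in $C^{k-1,\alpha}(J_{a/2})$. Then \eqref{CR} bounds $\log q$ in $C^{k,\alpha}(\Omega_{a/2})$. Hence $u$ is bounded in $C^{k+1,\alpha}(\Omega_{a/2})$, and the proposition follows by induction.
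\end{proof}

\begin{remark}\label{rem_smooth}
Formulas \eqref{CR} and \eqref{f}, and the weak form of \eqref{elliptic}, need only $u\in C^2$, $\partial_2u>0$ and $\Delta u=f(u)$. So the last induction also shows that such a solution of class $C^{2,\alpha}(\overline\Omega)$, constant on the walls and with smooth period function, is smooth.
\end{remark}

\section{Existence and uniqueness}\label{sec_exist}

Here we prove Theorem \ref{thm_main}. We use the von Mises coordinates $(x,r)=(x_1,u)\in S:=\T\times[0,m]$. If $\partial_2u>0$ and $x_2=h(x,r)$ describes the streamlines, then
\begin{equation}\label{vM}
\nabla u=G:=\frac{(-h_x,1)}{h_r},\qquad T(r)=\int_\T h_r\,dx,\qquad
\Delta u=-\partial_x\frac{h_x}{h_r}+\partial_r\frac{1+h_x^2}{2h_r^2}.
\end{equation}

Minimality comes from the classical calibration by vertical translates; compare \cite{AAC}.

\begin{lemma}\label{lem_min}
A regular steady function $u$ satisfies \eqref{stability} for all $\tilde u\in\cO(u)$.
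\end{lemma}

\begin{proof}
Regard $G$ and $P$ as functions of $(x,r)$. Then $\frac12|G|^2=B-P$, and \eqref{vM} gives $\partial_xG_1=\partial_rP$. Let $H(x,r)=\int_0^rG(x,t)\,dt$, so that $\partial_xH_1=P(x,r)-P(x,0)$. For $\tilde u\in\cO(u)$ it follows that
\[
G(x_1,\tilde u)\cdot\nabla\tilde u-\tfrac12|G(x_1,\tilde u)|^2
=\Div\big[H(x_1,\tilde u)\big]+P(x_1,0)-B(\tilde u).
\]
The integral of the right side does not depend on $\tilde u$, because $\tilde u$ has the same boundary values and the same distribution function as $u$. For $\tilde u=u$ it equals $\frac12E(u)$. Hence
\[
E(\tilde u)-E(u)=\|e\|_{L^2}^2,\qquad e:=\nabla\tilde u-G(x_1,\tilde u).
\]
The difference $y=\tilde u-u$ vanishes on the lower wall and satisfies $|\nabla y|\le|e|+C|y|$. Gronwall's inequality on vertical segments gives $\|y\|_{L^2}\le C\|e\|_{L^2}$, and \eqref{stability} follows.
\end{proof}

By \eqref{vM}, $u$ is steady if and only if $\Div D\mathcal L(\nabla h)$ is independent of $x$, where
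\[
\mathcal L(\xi)=\frac{1+\xi_1^2}{2\xi_2}.
\]
The Hessian of $\mathcal L$ is positive definite for $\xi_2>0$. Let $\Pi$ be the operator that subtracts the mean in $x$. Fix $\alpha\in(0,1)$ and set
\[
X=\{\phi\in C^{2,\alpha}(S):\ \phi|_{\partial S}=0,\ \Pi\phi=\phi\},\qquad
Y=\{g\in C^\alpha(S):\ \Pi g=g\}.
\]

\begin{lemma}\label{lem_iso}
Let $A\in C^{1,\alpha}(S)$ be a symmetric positive definite matrix field, and let $\cD\phi=\Div(A\nabla\phi)$. Then $\Pi\cD:X\to Y$ is an isomorphism.
\end{lemma}

\begin{proof}
If $\phi\in X$ and $\cD\phi$ depends only on $r$, then $\int_S\phi\,\cD\phi=0$, so $\phi=0$. This proves injectivity.

Let $\mu=1/A_{22}$, and define the function of $r$
\[
\cK\phi=\Big(\int_\T\mu\,dx\Big)^{-1}\int_\T\big(\mu\,\cD\phi-\phi_{rr}\big)\,dx .
\]
The second derivatives in the integrand are $\phi_{xx}$ and $\phi_{xr}$, and their coefficients are $C^{1,\alpha}$. Integration by parts in $x$ gives $\|\cK\phi\|_{C^\alpha}\le C\|\phi\|_{C^{1,\alpha}}$. By Schauder theory, $\cD-\cK$ is therefore Fredholm of index zero from $\{\phi\in C^{2,\alpha}(S):\phi|_{\partial S}=0\}$ to $C^\alpha(S)$. By construction,
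\[
\int_\T\mu\,(\cD-\cK)\phi\,dx=\frac{d^2}{dr^2}\int_\T\phi\,dx .
\]
So $\phi\in X$ whenever the left side vanishes. In particular the kernel of $\cD-\cK$ lies in $X$, and it is trivial by the first paragraph. Thus $\cD-\cK$ is invertible.

Given $g\in Y$, choose $k=k(r)$ with $\int_\T\mu(g-k)\,dx=0$, and solve $(\cD-\cK)\phi=g-k$. Then $\phi\in X$ and $\Pi\cD\phi=g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Lemma \ref{lem_min} gives \eqref{stability} for any steady $u\in\cO(u_0)$. Two such functions then have the same energy, so they coincide. It remains to prove existence.

Let $m$ and $T$ be the flux and the period function of $u_0$. For $t\in[0,1]$ define
\[
b_i^t=tb_i+(1-t)\int_\T b_i\,dx,\qquad
h^t(x,r)=b_0^t(x)+\frac{b_1^t(x)-b_0^t(x)}{|\Omega|}\int_0^rT .
\]
The channel $\Omega^t$ with walls $b_i^t$ has area $|\Omega|=\int_0^mT$. The function $h^t$ describes a regular function $\hat u^t$ on $\Omega^t$ with period function $T$, and $E(\hat u^t)$ is bounded uniformly in $t$. For $\phi\in X$, the function $h^t+\phi$ has the same walls and the same periods as $h^t$.

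Let $I$ be the set of $t\in[0,1]$ for which some $\phi\in X$ satisfies
\[
\partial_r(h^t+\phi)>0,\qquad \Pi\Div D\mathcal L\big(\nabla(h^t+\phi)\big)=0 .
\]
Since $h^0$ is independent of $x$, we have $0\in I$. By Lemma \ref{lem_iso} and the implicit function theorem, $I$ is open in $[0,1]$.

For $t\in I$, Remark \ref{rem_smooth} shows that $h^t+\phi$ describes a regular steady function $u^t\in\cO(\hat u^t)$. By Lemma \ref{lem_min}, $E(u^t)\le E(\hat u^t)$. So \eqref{hyp} holds with $M$ independent of $t$. Proposition \ref{prop_speed}, with $J=[0,m]$, bounds $\phi$ in $C^3(S)$ and bounds $\partial_r(h^t+\phi)$ from below, uniformly in $t\in I$. Hence $I$ is closed. It follows that $1\in I$, and $u^1\in\cO(u_0)$ is steady.
\end{proof}

\section{Fields with zeros}\label{sec_zero}

We turn to Corollary \ref{coro} and Theorem \ref{thm_sheet}. The necessity part of the corollary is a version of the rigidity arguments in \cite{DN,GXX2}.

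\begin{proof}[Proof of Corollary \ref{coro}]
Assume (i). Up to sign and a constant, the stream function of $(V(x_2),0)$ is regular. The proof of Theorem \ref{thm_main} gives a regular steady function on $\Omega$ with the same flux and periods. The coordinates $(r,\varphi)$ of the two flows then define the required diffeomorphism.

Now suppose that $V$ has a zero, and let $J$ be a component of $\{V\ne0\}$ in $[0,1]$. Then $J$ contains at most one of the points $0$ and $1$. Choose a channel of area one with $\min(b_1-b_0)<|J|$, such that the wall corresponding to that point, if there is one, is straight. Assume that (ii) holds, and let $U$ be the image of $\T\times J$.

The streamlines in $U$ are isotopic to the walls, so they have zero net turning. Hence \eqref{K}, which does not otherwise use the graph property, holds in $U$. Their curvatures are bounded, since they are the images of horizontal circles under a fixed diffeomorphism. At each end of $J$, either $q\to0$ or the streamline is straight, so $K\to0$. By \eqref{K}, $\theta$ is constant in $U$. Thus $U$ is a horizontal strip of height $|J|$, which does not fit in $\Omega$.
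\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_sheet}]
Let $T_0$ be the period function of $z_0$. For $0\le\eps\le1$ put
\[
U_\eps(t)=\int_0^t\sqrt{\Psi'^2+\eps},\qquad k_\eps(t)=\frac{U_\eps'(t)}{T_0(t)} .
\]
The functions $k_\eps$ are uniformly Lipschitz, and $U_0$ is strictly increasing. For $\eps>0$, Theorem \ref{thm_main} provides $z_\eps\in\cO(z_0)$ such that $w_\eps=U_\eps\circ z_\eps$ is steady and
\begin{equation}\label{min_eps}
E(w_\eps)\le E(U_\eps\circ\tilde z)\qquad\hbox{for all }\tilde z\in\cO(z_0).
\end{equation}
The period of $w_\eps$ on $\{z_\eps=t\}$ is $1/k_\eps(t)$. So \eqref{hyp} holds uniformly in $\eps$, and Proposition \ref{prop_TC} gives $B_\eps\le C$.

\emph{Step 1: the limit.} By Lemma \ref{lem_modulus}, along a sequence $\eps\to0$ we have $w_\eps\to w$ and $z_\eps\to z=U_0^{-1}\circ w$ uniformly. The function $z$ has the same distribution function as $z_0$, so its level sets are null sets. By Lemma \ref{lem_graph}, $z$ is nondecreasing along every upward segment steeper than $L$. It is strictly increasing there, since otherwise it would be constant on an open set. Hence its level sets are $L$-Lipschitz graphs.

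Let $\Sigma=z^{-1}(Z)$. By Proposition \ref{prop_speed}, $w_\eps\to w$ smoothly on compact subsets of $\overline\Omega\setminus\Sigma$, and $\partial_2w>0$ there. The pressures $P_\eps$, normalized by \eqref{B}, converge there as well. In particular they are bounded on the walls. The maximum principle for \eqref{elliptic} gives $|P_\eps|\le C$ in $\Omega$. Therefore
\[
|\nabla w_\eps|^2=2\big(B_\eps(w_\eps)-P_\eps\big)\le C .
\]
Off $\Sigma$ we have $\nabla u=\pm\nabla w$, and $|\nabla(\Psi\circ z_\eps)|\le|\nabla w_\eps|$ everywhere. By dominated convergence, $\Psi\circ z_\eps\to u$ in $H^1$ and $E(w_\eps)\to E(u)$. With \eqref{min_eps} this proves (i). Likewise $\nabla^\perp w_\eps\otimes\nabla^\perp w_\eps\to\bv\otimes\bv$ in $L^1$, and $P_\eps$ converges in $L^1$. This proves (ii).

\emph{Step 2: the current sheet.} For $t\notin Z$ let
\[
\beta(t)=\frac12\int_{\{z=t\}}q^2\,dx_1,\qquad \gamma(t)=\int_{\{z=t\}}q\,ds .
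\]
Since $q$ is bounded, $\beta/C\le\gamma\le C\sqrt\beta$. Passing to the limit in the integrated form of \eqref{Bode}, we find that $\beta-\gamma k_0$ extends to a Lipschitz function on $[0,1]$, with derivative at most $C\sqrt\beta$ in absolute value. Also $k_0(t)\le C|t-c|$. Hence $\beta$ has a two-sided limit $\beta(c)$ at $c$.

The circulation of $\bv$ along $\{z=t\}$ is $\pm\gamma(t)$, and its sign changes with that of $\Psi'$. So (iii) follows once we show that $\beta(c)>0$.

Suppose that $\beta(c)=0$. Then $s(d)=\sup_{0<|t-c|\le d}\beta(t)$ satisfies $s(d)\le Cd\sqrt{s(d)}$, so $\beta(t)\le C(t-c)^2$. Put $r=U_0(t)$ and $r_*=U_0(c)$. As $\Psi''(c)\ne0$, this reads $\beta\le C(r_*-r)$ for $t<c$.

In $\{z<c\}$ the function $w$ is smooth and steady. Since the lower wall is straight, $K(0)=0$, and \eqref{K} gives
\[
K(r)=\int_{\{w<r\}}q^2|\nabla\theta|^2\,dx\qquad(0\le r<r_*).
\]
On the other hand, integration by parts along $\Gamma_r=\{w=r\}$ and the relation $\partial_sq=-q\partial_n\theta$ give $K(r)=\int_{\Gamma_r}\theta\,q^2\partial_n\theta\,ds$. Both $\theta$ and $q$ are bounded, so
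\[
K(r)^2\le C\int_{\Gamma_r}q^3\,ds\int_{\Gamma_r}q|\nabla\theta|^2\,ds\le C(r_*-r)\,K'(r).
\]
If $K(r_0)>0$ for some $r_0<r_*$, then $(-1/K)'\ge1/(C(r_*-r))$ on $(r_0,r_*)$. This is impossible, because the right side is not integrable while $-1/K$ is bounded on that interval. Hence $K\equiv0$, and $\theta\equiv0$ in $\{z<c\}$.

So $\{z<c\}$ is a horizontal strip resting on the lower wall. Its height equals its area $|\{z_0<c\}|$, which exceeds $\min b_1$. This contradiction shows that $\beta(c)>0$ and proves (iii).
\end{proof}

\end{document}
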